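\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\map}{\mathrm{map}}
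\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\MT}{\mathrm{MTSO}}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ch}{\mathrm{char}}

\title[Fibrewise bordism over spheres]{Periodic self-maps and fibrewise bordism of manifold bundles over spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that characteristic classes do not decide whether a smooth bundle over a simply connected base is a fibrewise boundary. For each $k\geq 2$ and all large $d$, the bordism group of bundles of closed oriented $d$-manifolds over $S^k$ is not finitely generated. Infinitely many independent classes are given by bundles whose classifying maps become nullhomotopic after one suspension.

The proof has three parts: (a) extract a bordism invariant from the Wang operator on Morava $E$-theory, (b) use disjunction to realize maps between generalized Moore spectra as Wang operators of smooth bundles, (c) arrange such maps in a cycle which is closed up by a $v_n$-self-map.
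\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context: bordism of families}

By a \emph{bundle} over a finite CW complex $B$ we mean a smooth fibre bundle with compact oriented fibres. A bundle with closed $d$-dimensional fibres \emph{bounds} if it is the fibrewise boundary of a bundle with $(d+1)$-dimensional fibres. Modulo those which bound, the bundles with closed $d$-dimensional fibres form an abelian group $\Delta_d(B)$ under disjoint union. Bordism of families was considered as early as 1966, by Shih \cite{Shih}.

If $B$ is a point, $\Delta_d(B)$ is the oriented bordism group, which is detected by characteristic numbers. The group $\Delta_d(S^1)$ is the bordism group of diffeomorphisms, which was introduced by Browder \cite{Browder} and computed by Kreck \cite{Kreck} for $d\geq 4$. The class of a diffeomorphism is determined by the bordism classes of the manifold and of the mapping torus, together with, for even $d$, the Witt class of its action on the middle homology.

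For a general base, obstructions to bounding come from characteristic classes. A bundle has a parametrized Pontrjagin--Thom map $B\to\Omega^\infty\MT(d)$, and there is a cofibre sequence
\[
\Sigma^\infty BSO(d+1)_+\to\MT(d)\to\Sigma\MT(d+1).
\]
Giansiracusa and Tillmann \cite{GT} proved that the Pontrjagin--Thom map of a bundle which bounds lifts to the first term. Hence there is a homomorphism
\[
\PT:\Delta_d(B)\to[B,\Omega^{\infty-1}\MT(d+1)]
\]
to a finitely generated group. Its source is the set of components of the parametrized cobordism category of Raptis and Steimle. They note in \cite[\S 2]{RS} that the homotopy type of this category is not known in general; for $B=*$ it is given by \cite{GMTW}.

One cannot expect $\PT$ to be injective for all $B$ (compare \cite[\S 5.2]{Ayala}), and Kreck's Witt class shows that it is not injective for $B=S^1$ and even $d$. But that invariant is made from the monodromy, which suggests the following question.

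\begin{question}\label{question}
Let $B$ be simply connected, and let $d$ be large compared to $\dim B$. Is $\PT$ injective? Is $\Delta_d(B)$ at least finitely generated?
\end{question}

This asks for the converse of the theorem of Giansiracusa and Tillmann, and it is the first case of the problem of Raptis and Steimle. We have not seen it singled out in print, and we know of no published result which decides it for any sphere $S^k$, $k\geq 2$.

\subsection{Main result}

Both parts of Question \ref{question} have a negative answer for all these spheres.

\begin{MainThm}\label{thm:A}
For each $k\geq 2$ there is $d_0$ with the following property. For every $d\geq d_0$, there are bundles $\cE_1,\cE_2,\ldots$ over $S^k$ with closed $d$-dimensional fibres $F_1,F_2,\ldots$ such that
\begin{enumerate}
\item the classes of the $\cE_j$ are linearly independent in $\Delta_d(S^k)\otimes\bF_2$,
\item each $F_j$ is a simply connected rational homology sphere which embeds into $S^{d+1}$,
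\item each classifying map $S^k\to B\Diff^+(F_j)$ becomes nullhomotopic after one suspension.
\end{enumerate}
In particular, the kernel of $\PT$ is not finitely generated.
\end{MainThm}

By (3), every characteristic class of $\cE_j$, in every cohomology theory, agrees with that of the trivial bundle $S^k\times F_j$. By (2), this trivial bundle bounds. So no characteristic class detects that $\cE_j$ does not bound, and $\PT(\cE_j)=0$.

The bundles are detected by new invariants, one for each chromatic height. For a prime $p$, let $\cP_p$ be the multiplicative monoid of monic polynomials in $\bF_p[z]$ with nonzero constant term, modulo squares. This is an $\bF_2$-vector space, with the infinitely many monic irreducible polynomials other than $z$ as a basis.

\begin{MainThm}\label{thm:B}
Let $k\geq 2$ and $n\geq1$, and let $p\equiv 1\pmod{4(k-1)}$ be a prime.
\begin{enumerate}
\item For each $d\equiv n\pmod 2$, Definition \ref{defn:chi} gives a homomorphism
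\[
\chi_{p,n}:\Delta_d(S^k)\to\cP_p .
\]
It does not change when the fibres are multiplied by $\CP^2$.
\item If $d+n\equiv0\pmod 4$ and $d$ is large in terms of $k$, $p$ and $n$, then $\chi_{p,n}$ is surjective. Each value is attained by a bundle which has properties (2) and (3) of Theorem \ref{thm:A}, and on which all $\chi_{p',n'}$ with $p'\neq p$ or $n'<n$ are trivial.
\end{enumerate}
\end{MainThm}

\begin{MainCor}\label{cor:C}
Let $B$ be a finite complex, and suppose that for some $k\geq2$ there are maps $S^k\to B\to S^k$ whose composition has nonzero degree. Then the kernel of $\PT$ on $\Delta_d(B)$ is not finitely generated, for all large $d$.
\end{MainCor}

\begin{rem}\label{rem:intro}
\begin{enumerate}
\item By Theorem \ref{thm:B} (2), any finite set of the invariants $\chi_{p,n}$ with $d+n\equiv 0\pmod 4$ is jointly surjective for large $d$. So no finite set of primes and heights accounts for all of them.
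\item By Theorem \ref{thm:B} (1), the classes survive in the colimit of the groups $\Delta_{d+4j}(S^k)$ along multiplication by $\CP^2$.
\item For $n=1$ it suffices that $d\geq 6p+2k-3$, see Remark \ref{rem:bound}. For example, $\Delta_d(S^2)$ is not finitely generated for $d=31,35,39,\ldots$. For general $n$, our bound depends on the periods in the Hopkins--Smith theorem.
\item We do not compute $\Delta_d(S^k)$, and our invariants say nothing about it after inverting $2$. Corollary \ref{cor:C} does not cover all simply connected bases; $\CP^2$ is an example which is left open.
\end{enumerate}
\end{rem}

\subsection{Relation to Kreck's work}

Over $S^k$, the substitute for the monodromy is the Wang operator $\theta$, which changes degrees by $k-1$. On ordinary homology it is nilpotent, so it has no nonzero eigenvalues from which a Witt class like Kreck's could be made. On a periodic theory $\theta$ can have nonzero eigenvalues, and these are what $\chi_{p,n}$ records.

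The proof of bordism invariance is the classical argument with Lagrangians, as in \cite{Kreck} or in the Fox--Milnor condition for slice knots \cite{FM}. It is applied to a linking form whose degree is shifted by the height $n$, which is why the four heights $n=1,\ldots,4$ cover all dimensions. In particular, there are infinitely many invariants in odd dimensions as well, where Kreck's groups are finitely generated.

\subsection{Method of proof and plan of the paper}

In \S\ref{sec:invariant}, we construct $\chi_{p,n}$. The main point is that the part of the Morava $E$-theory of the fibre on which $\theta$ is invertible has finite length (Proposition \ref{prop:finite}). It is therefore self-dual by local duality, and we take the characteristic polynomial of $\theta^4$ on its middle degree.

In \S\ref{sec:geometry}, we construct a manifold $F$ whose stable homotopy type, apart from the bottom and top cells, is a wedge of generalized Moore spectra. It has many different nullbordisms. Sliding handles in any one of them, by means of the disjunction theorem of Hatcher and Quinn, gives bundles with fibre $F$ whose Wang operators are elementary matrices (Proposition \ref{prop:elementary}). Each of these bundles bounds.

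In \S\ref{sec:proofs}, we add such bundles in the group $\pi_k(B\Diff^+(F))$. Wang operators are additive, but characteristic polynomials are not, and the sum no longer bounds. The use of the Wang operator as an additive invariant, subject to a symmetry condition, occurs for $k=2$ and ordinary homology in work of Ebert and Reinhold \cite[\S 4.3]{ER}.

\subsubsection*{Notations}

We fix $k\geq2$, $n\geq 1$ and a prime $p\equiv1\pmod{4(k-1)}$, and we put
\[
m:=k-1,\qquad q:=\frac{p^n-1}{2m}.
\]
The number $q$ is even and prime to $p$. We write $\bD X$ for the Spanier--Whitehead dual of a finite spectrum, and $I$ for the unit interval. Corners are rounded without comment.

\section{Wang operators in Morava \texorpdfstring{$E$}{E}-theory}\label{sec:invariant}

\subsection{Some facts from chromatic homotopy theory}

Let $R:=\bZ_p[[u_1,\ldots,u_{n-1}]]$ and $u_0:=p$. This is a complete regular local ring of dimension $n$, with maximal ideal $\fm=(u_0,\ldots,u_{n-1})$. We also write $v_0:=p$.

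\begin{thm}[Goerss--Hopkins--Miller]\label{thm:E}
There is an $E_\infty$-ring spectrum $E$ with $\pi_*E=R[w^{\pm1}]$, $|w|=4m$, and a Landweber exact map $BP\to E$ of homotopy ring spectra with
\[
v_j\mapsto u_jw^{(p^j-1)/2m}\quad(j<n),\qquad v_n\mapsto w^q,\qquad v_j\mapsto0\quad(j>n).
\]
\end{thm}

\begin{proof}[References]
The Lubin--Tate spectrum of the Honda formal group of height $n$ over $\bF_p$ has homotopy ring $R[u^{\pm1}]$ with $|u|=2$. By \cite{GH}, it is an $E_\infty$-ring with an action of $\bZ_p^\times$, which fixes $R$ and rescales $u$. Take the homotopy fixed points of the subgroup of order $2m$, and put $w=u^{2m}$.
\end{proof}

Since $MSp\to MSO$ is an equivalence away from $2$, the complex orientation of $E$ yields a ring map $MSO\to E$. We fix it, so that compact oriented manifolds have fundamental classes in $E$-homology.

\begin{thm}[Hopkins--Smith, Hovey--Strickland]\label{thm:moore}
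There are powers $e_0,e_1,\ldots$ of $p$, finite $p$-local spectra $Y_0=\bS_{(p)},Y_1,\ldots$ and self-maps $\nu_j:\Sigma^{e_j|v_j|}Y_j\to Y_j$ with cofibre $Y_{j+1}$, such that
\begin{enumerate}
\item $BP_*Y_j=BP_*/(v_0^{e_0},\ldots,v_{j-1}^{e_{j-1}})$, and $\nu_j$ induces multiplication by $v_j^{e_j}$,
\item $Y_j$ is $K(l)$-acyclic for $l<j$, and $\nu_j$ is a $K(j)$-equivalence,
\item $\bD Y_j\simeq\Sigma^{-\delta_j}Y_j$, where $\delta_j=\sum_{l<j}(e_l|v_l|+1)$ is the dimension of the top cell.
\end{enumerate}
\end{thm}

\begin{proof}[References]
These are generalized Moore spectra. They exist by the periodicity theorem \cite{HopkinsSmith}; see \cite[\S 4]{HoveyStrickland} for the form stated here, and \cite[Proposition 4.18]{HoveyStrickland} for (3).
\end{proof}

Let $\bI$ be the injective hull of the $R$-module $\bF_p$. For an $R$-module $P$ of finite length, we write $P^*:=\Hom_R(P,\bI)$. For a perfect $E$-module $L$, we write $L^\vee$ for its $E$-linear dual.

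\begin{lem}\label{lem:uct}
Let $L$ be a perfect $E$-module whose homotopy groups have finite length over $R$. Then there is a perfect pairing
\[
\langle-,-\rangle:\pi_{-a-n}(L^\vee)\times\pi_a(L)\to\bI
\]
which is natural in $L$.
\end{lem}

\begin{proof}
If $P$ has finite length, local duality says that $\Ext^s_R(P,R)=0$ for $s\neq n$, and that $\Ext^n_R(P,R)\cong P^*$ naturally. So the universal coefficient spectral sequence \cite[Theorem IV.4.1]{EKMM} for $\pi_*L^\vee$ is concentrated on the line $s=n$.
\end{proof}

\subsection{The Wang map}

A bundle over $S^k$ with fibre $W$ is given by a clutching function $\gamma:(S^m,*)\to(\Diff^+(W),\id)$. The image of $[\gamma]$ under the homomorphism
\[
\pi_m(\Diff^+(W))\to\pi_m(\map(\Sigma^\infty W_+,\Sigma^\infty W_+),\id)\cong[\Sigma^m\Sigma^\infty W_+,\Sigma^\infty W_+]
\]
is the \emph{Wang map} $\theta$. It induces the Wang operators $\theta_*$ and $\theta^*$ in homology and cohomology. By construction, $\theta$ is additive in $[\gamma]$, and conjugating $\gamma$ by a diffeomorphism conjugates $\theta$. It depends only on the underlying fibration, and it is natural for fibrewise maps.

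\begin{lem}\label{lem:PD}
Let the fibre $F$ be closed of dimension $d$, and let $\PD:E^a(F)\to E_{d-a}(F)$ be the Poincar\'e duality isomorphism. Then $\PD\circ\theta^*=\pm\theta_*\circ\PD$, with a sign that depends only on $m$, $d$ and the parity of $a$.
\end{lem}

\begin{proof}
The map $\Phi(\xi,x)=(\xi,\gamma(\xi)x)$ is an orientation-preserving diffeomorphism of $S^m\times F$. It fixes the fundamental class, because that class comes from $MSO$. Hence
\[
\Phi_*\bigl(\Phi^*(1\times x)\cap[S^m\times F]\bigr)=(1\times x)\cap[S^m\times F]
\]
for $x\in E^a(F)$. Up to Koszul signs, we have $\Phi^*(1\times x)=1\times x+\omega\times\theta^*x$, where $\omega\in\tilde E^m(S^m)$ is the generator, and $\Phi_*([S^m]\times y)=[S^m]\times y+[*]\times\theta_*y$. Comparing the coefficients of $[*]$ proves the claim.
\end{proof}

\subsection{The periodic part}

Let $P$ be a finitely generated $R$-module with an endomorphism $t$. The ring $\mathrm{End}_R(P)$ is profinite, so the powers $t^{a!}$ converge to an idempotent. We call its image the \emph{periodic part} of $P$. The map $t$ is invertible on the periodic part and topologically nilpotent on the complement. Taking the periodic part is an exact functor of $(P,t)$.

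Now let $X$ be a finite spectrum with a map $\theta:\Sigma^mX\to X$. Then
\[
t:=w^{-1}\theta^4
\]
is an endomorphism of the $E$-module $E\wedge X$, and hence of its dual $E^X$. We write $M_a(X)\subset E_a(X)$ and $M^a(X)\subset E^a(X)$ for the periodic parts. On these groups $\theta$ is invertible.

\begin{prop}\label{prop:finite}
The $R$-modules $M_a(X)$ have finite length.
\end{prop}

\begin{proof}
We show by downward induction on $j=n,\ldots,0$ that the modules $M_a(X\wedge Y_j)$, formed with $\theta\wedge1$, have finite length. The case $j=0$ is the claim. For $j=n$, already $E_a(X\wedge Y_n)$ has finite length, by induction over the cells of $X$.

Let $j<n$, and put $Z=X\wedge Y_j$ and $\nu=1\wedge\nu_j$. The self-maps $\theta$ and $\nu$ of $Z$ commute. Since $\nu_j-v_j^{e_j}$ is zero on $E_*Y_j$, the cell filtration of $X$ shows that
\begin{equation}\label{eqn:nu}
\nu-v_j^{e_j}\ \text{is nilpotent on}\ E_*Z .
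\end{equation}

We first find a self-map $\Pi$ of $Z$ which is zero on $K(j)_*Z$ and surjective on $M_*(Z)$. For $j=0$, a high power of $\theta$ will do, since the rational homology of $Z$ is bounded. For $j>0$, choose $a,a'>0$ such that $\theta^a$ and $\nu^{a'}$ have the same degree. Then $\theta^a\nu^{-a'}$ lies in the finite ring of degree $0$ endomorphisms of the $K(j)_*$-module $K(j)_*Z$. After multiplying $a$ and $a'$ by the same integer, it is idempotent, and so
\[
\Pi:=\theta^a(\theta^a-\nu^{a'})
\]
is zero on $K(j)_*Z$. On $M_*(Z)/\fm M_*(Z)$, the map $\theta$ is invertible, and $\nu$ is nilpotent by \eqref{eqn:nu}. Hence $\Pi$ is surjective on $M_*(Z)$, by Nakayama's lemma.

The telescope $\Pi^{-1}Z$ is $K(l)$-acyclic for all $l\leq j$. By \cite[Theorem 2.1]{Ravenel}, $v_j^{-1}BP$ has the same acyclic spectra as $K(0)\vee\ldots\vee K(j)$. Landweber exactness now gives $(v_j\Pi)^{-1}E_*Z=0$. As $E_*Z$ is finitely generated, it is annihilated by a power of $v_j\Pi$. Therefore $v_j$ is nilpotent on $M_*(Z)$, and by \eqref{eqn:nu} so is $\nu$.

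Finally, the cofibre sequence of $\nu$ embeds $M_*(Z)/\nu M_*(Z)$ into $M_*(X\wedge Y_{j+1})$, which has finite length in each degree. Since $\nu$ is nilpotent, the same is true for $M_*(Z)$.
\end{proof}

The powers $t^{a!}$ also converge in the profinite ring $\pi_0\mathrm{End}_E(E\wedge X)$. So $M_*(X)$ and $M^*(X)$ are the homotopy groups of a summand of $E\wedge X$ and of its dual. Lemma \ref{lem:uct} and Proposition \ref{prop:finite} yield isomorphisms
\begin{equation}\label{eqn:dual}
M^{a+n}(X)\cong M_a(X)^* .
\end{equation}
They commute with $t$, and they are natural for maps which commute with $\theta$.

For an $R$-module $P$ of finite length with an endomorphism $t$, put
\[
\ch(P):=\prod_{a\geq0}\det\bigl(z-t\mid\fm^aP/\fm^{a+1}P\bigr)\in\bF_p[z].
\]
This polynomial records the composition factors of the $R[t]$-module $P$. Hence it is multiplicative in short exact sequences, and $\ch(P^*)=\ch(P)$.

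\begin{lem}\label{lem:zq}
We have $\ch(M^a(X))=f(z^q)$ for a unique monic $f\in\bF_p[z]$, and $f(0)\neq0$.
\end{lem}

\begin{proof}
Let $\bW$ be the ring of Witt vectors of $\bF_{p^n}$, and let $\zeta\in\bW$ be a primitive $q$th root of unity. The continuous $\bW$-algebra automorphism of $\bW\otimes_{\bZ_p}E_*$ given by $w\mapsto\zeta w$ and $u_j\mapsto\zeta^{-(p^j-1)/2m}u_j$ fixes the image of $BP_*$. By Landweber exactness, it acts on $\bW\otimes_{\bZ_p}E^a(X)$. It commutes with $\theta$, so it conjugates $t$ to $\zeta^{-1}t$, and it preserves the periodic part and its $\fm$-adic filtration. Thus the roots of $\ch(M^a(X))$, with their multiplicities, are permuted by multiplication with the reduction of $\zeta$. They are nonzero because $t$ is invertible.
\end{proof}

\subsection{The invariant}

\begin{defn}\label{defn:chi}
Let $d\equiv n\pmod 2$ and $i:=(d+n)/2$. Let $\cE$ be a bundle over $S^k$ with closed $d$-dimensional fibre $F$, and equip $\Sigma^\infty F_+$ with the Wang map. Write $\ch(M^i(F))=f(z^q)$. We define $\chi_{p,n}(\cE)\in\cP_p$ to be the class of $f$.
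\end{defn}

\begin{proof}[Proof of Theorem \ref{thm:B} (1)]
It is clear that $\chi_{p,n}$ takes disjoint unions to products. When Lemma \ref{lem:PD} is applied four times, each sign occurs an even number of times, so $\PD$ commutes with $t$.

Suppose that $\cE$ is the boundary of a bundle with fibre $W$. The inclusion $\iota:F\to W$ commutes with the Wang maps. By Poincar\'e--Lefschetz duality, $\PD$ maps the image of $\iota^*:E^i(W)\to E^i(F)$ onto the kernel of $\iota_*:E_{d-i}(F)\to E_{d-i}(W)$. Taking periodic parts gives an exact sequence of $R[t]$-modules
\[
0\to\im\bigl(\iota^*|_{M^i(W)}\bigr)\to M^i(F)\to\im\bigl(\iota_*|_{M_{d-i}(F)}\bigr)\to0 .
\]
Since $(d-i)+n=i$, the two maps $\iota^*$ and $\iota_*$ are dual to each other under \eqref{eqn:dual}. So the outer terms are dual, and $f(z^q)=\ch(M^i(F))$ is a square. Because $q$ is prime to $p$, the substitution $z\mapsto z^q$ takes distinct irreducible polynomials other than $z$ to coprime squarefree polynomials. Hence $f$ is a square, and $\chi_{p,n}$ is defined on $\Delta_d(S^k)$.

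For the last claim, we have
\[
M^{i+2}(F\times\CP^2)\cong M^{i+2}(F)\oplus M^i(F)\oplus M^{i-2}(F)
\]
as $R[t]$-modules. The outer summands are dual by \eqref{eqn:dual} and Poincar\'e duality, so together they contribute a square.
\end{proof}

\section{Construction of smooth bundles}\label{sec:geometry}

\subsection{Hypersurfaces with two handle descriptions}

Let $A\subset S^a$ be a compact submanifold of codimension $0$, and let $A'$ be the closure of its complement. We put
\[
\sigma A:=D^{a+1}\times\partial I\,\cup\,A\times I\ \subset\ \partial(D^{a+1}\times I)=S^{a+1}.
\]
Thus $\sigma A$ consists of two discs glued along $A$, and $\sigma A\simeq\Sigma A$. The closure of its complement is $A'\times I$, and its boundary is the double of $A'$.

Let $K\subset S^{d-1}$ be such a submanifold. Assume that $K$ and $K'$ are simply connected and that $\tilde H_*(K;\bZ)$ is finite. Define
\[
A^+:=K\times I\subset S^d,\qquad A^-:=K'\times I\subset S^d.
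\]
Let $N^+:=\sigma A^+\subset S^{d+1}$, let $N^-$ be the closure of its complement, and let $G:=N^+\cap N^-$ be the common boundary.

\begin{lem}\label{lem:block}
\begin{enumerate}
\item There are diffeomorphisms $N^\pm\cong\sigma A^\pm$.
\item The manifold $G$ is simply connected. It contains copies $C^\pm$ of $(A^\mp)'$ such that $C^\pm\to N^\pm$ is a homotopy equivalence and $C^\pm\to N^\mp$ is nullhomotopic.
\item There is an orientation-preserving diffeomorphism $\rho$ of $S^{d+1}$ which preserves $N^+$ and $N^-$, and which acts by $-1$ on $\tilde E^*(N^\pm)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $(A^+)'=\sigma K'$ and hence $N^-=\sigma K'\times I$. This consists of two copies of the disc $D^d\times I$, glued along $K'\times I$, and so it is diffeomorphic to $\sigma A^-$.

(2) By (1), $G$ is the double of $(A^\mp)'$, and we let $C^\pm$ be one half of the double. Then $C^+\simeq\Sigma K\simeq N^+$ and $C^-\simeq\Sigma K'\simeq N^-$ are simply connected, and so is $G$. The inclusion $C^\pm\to N^\mp$ factors through a disc. As $C^\pm$ is a retract of $G$, its homology injects into
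\[
H_a(G)\cong H_a(N^+)\oplus H_a(N^-)\qquad(0<a<d).
\]
So $H_a(C^\pm)\to H_a(N^\pm)$ is an injection of finite groups of the same order, and hence an isomorphism. In degrees $a\geq d$ both groups vanish.

(3) Let $\rho$ be the product of the reflections in the two interval factors of $S^{d+1}=\partial(D^d\times I\times I)$. On $N^+\simeq\Sigma K$, the second reflection reverses the suspension coordinate, and the first is homotopic to the identity. On $N^-\simeq\Sigma K'$, their roles are exchanged.
\end{proof}

\subsection{The fibres}\label{subsec:fibres}

From now on, we assume that $d+n\equiv0\pmod4$, so that $i=(d+n)/2$ is even. Put $Y:=Y_n$ and $\delta:=\delta_n$. Then
\[
E_*Y=(R/J)[w^{\pm1}],\qquad J=(u_0^{e_0},\ldots,u_{n-1}^{e_{n-1}}),
\]
and the length $\ell=e_0\cdots e_{n-1}$ of $R/J$ is odd. All $|v_j|$ are divisible by $8m$, and so $\delta\equiv n\pmod{8m}$. Let
\[
s:=2e_nq,\qquad c:=\frac{d-\delta}{2},\qquad h:=c+\delta+sm-1 .
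\]
The number $s$ is divisible by $4$, and $\nu_n$ is a map $\Sigma^{2sm}Y\to Y$ which induces an isomorphism in $E$-theory. Since $h-d/2$ does not depend on $d$, we may take $d$ so large that
\begin{equation}\label{eqn:range}
3h+k\leq2d-3,\qquad h+k\leq d-1 .
\end{equation}

Let $r\geq1$. Choose a simply connected finite simplicial complex $Z$ whose suspension spectrum is a suspension of $Y$. The wedge of $r$ copies of $Z$ embeds into the sphere of dimension $2\dim Z+1$. Suspending this embedding, we obtain, for $0\leq j\leq s$, a polyhedron of codimension at least $3$ in $S^{d-1}$ whose suspension spectrum is $\bigvee^r\Sigma^{c+jm-1}Y$. This requires $d$ to be large, but the bound does not depend on $r$.

Let $K_j$ be a smooth regular neighbourhood of this polyhedron, and let $A_j^\pm$, $N_j^\pm$, $C_j^\pm$ and $G_j$ be the manifolds of Lemma \ref{lem:block} for $K_j$. By Alexander duality and Theorem \ref{thm:moore} (3), we can fix equivalences
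\begin{equation}\label{eqn:Nj}
\Sigma^\infty N_j^\pm\simeq\bigvee^r\Sigma^{c\pm jm}Y .
\end{equation}
The cells of these spectra lie in dimensions between $d-h-1$ and $h+1$. The manifolds $K_j$, $K_j'$ and $\partial K_j$ are simply connected. Hence Smale's theorem on minimal handle decompositions \cite{Smale} shows that $A_j^\pm$ has a handle decomposition with all indices at most $h$.

\begin{rem}\label{rem:bound}
For $n=1$, one can take $Y=\bS/p$ and the Adams self-map, so that $\delta=1$ and $sm=p-1$. Then \eqref{eqn:range} holds for $d\geq6p+2k-3$. For such $d$, a $3$-dimensional Moore complex $Z$ gives the required embeddings.
\end{rem}

Our fibre is
\[
F:=G_0\#G_1\#\cdots\#G_s .
\]
It is a simply connected rational homology sphere, and it embeds into $S^{d+1}$. The choice of discs for the connected sum only changes $F$ by a diffeomorphism which commutes up to homotopy with the pinch maps $F\to G_j$. We shall use this freely.

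Let $X$ be the wedge of all the spectra $\Sigma^\infty N_j^\pm$. The maps $F\to G_j\to N_j^\pm$ define a map $\Sigma^\infty F_+\to X$. By Lemma \ref{lem:block} (2), it has a section, and $\Sigma^\infty F_+\simeq\bS\vee X\vee\Sigma^d\bS$. Therefore the $R$-torsion submodule of $E^*(F)$ is
\[
V:=E^*(X)=\bigoplus_{j=0}^s(V_j^+\oplus V_j^-),\qquad V_j^\pm:=\tilde E^*(N_j^\pm),
\]
and similarly in homology. Every Wang operator preserves $V$. We use $w$ to identify degrees modulo $4m$. By \eqref{eqn:Nj} and the self-duality of $Y$, and since $c+\delta\equiv i\pmod{4m}$,
\begin{equation}\label{eqn:degrees}
V_j^\pm\ \text{is free of rank $r$ over $R/J$ and lies in degree}\ i\pm jm\pmod{4m}.
\end{equation}

\subsection{The linking form}

Let $L:=E^X$. The cup product and the fundamental class of $F$ give a map of $E$-modules
\[
\beta:L\wedge_EL\to E^{F_+}\wedge_EE^{F_+}\to E^{F_+}\to\Sigma^{-d}E .
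\]
The homotopy groups of $L\wedge_EL$ have finite length, so Lemma \ref{lem:uct} applies to $\beta\in\pi_d(L\wedge_EL)^\vee$. For $x,y\in V$ with $|x|+|y|=d+n$, we define
\[
b(x,y):=\langle\beta,x\wedge y\rangle\in\bI .
\]
We extend $b$ by periodicity, and by zero in all other degrees.

\begin{lem}\label{lem:form}
\begin{enumerate}
\item $b(y,x)=(-1)^{|x||y|}b(x,y)$.
\item The form $b$ is perfect. For the Wang operator of any bundle with fibre $F$, we have $b(\theta^*x,y)=\pm b(x,\theta^*y)$, with a sign depending only on the degrees.
\item $b(V_j^\epsilon,V_l^{\epsilon'})=0$ unless $j=l$ and $\epsilon'=-\epsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) As $E^{F_+}$ is a commutative $E$-algebra, $\beta$ is invariant under the flip. Apply the naturality in Lemma \ref{lem:uct} to the flip.

(2) Naturality for the map $x\wedge1$ from a suspension of $L$ to $L\wedge_EL$ shows that $b(x,y)=\pm\langle\PD x,y\rangle$. Here $\PD$ restricts to an isomorphism of torsion submodules $V\to E_*(X)=\pi_*L^\vee$. So both claims follow from Lemmas \ref{lem:uct} and \ref{lem:PD}.

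(3) For any choice of signs $\epsilon_0,\ldots,\epsilon_s$, the manifold $F$ is the boundary of the boundary connected sum $N$ of the $N_j^{\epsilon_j}$, suitably oriented. The summand of $L$ belonging to these signs maps to $E^{F_+}$ through the ring $E^{N_+}$. Since $[F]$ maps to zero in $E_d(N)$, the restriction of $\beta$ to the smash square of this summand is zero.
\end{proof}

\subsection{Using the disjunction theorem}

\begin{thm}[Hatcher--Quinn]\label{thm:disjunction}
Let $A$ and $Q$ be compact $d$-manifolds which have handle decompositions with indices at most $h\leq d-3$, and let $Q$ be embedded in $\bR^d$. Then
\[
\Emb(A,\bR^d\setminus Q)\to\Emb(A,\bR^d)\times\map(A,\bR^d\setminus Q)
\]
is $(2d-3h-3)$-connected.
\end{thm}

\begin{proof}[References]
This is the case of a single submanifold in \cite[Theorem E]{GK}, combined with the contractibility of $\map(A,\bR^d)$. That case goes back to \cite{HQ}.
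\end{proof}

\begin{prop}\label{prop:elementary}
Let $j\neq l$ and $\epsilon,\epsilon'\in\{+,-\}$, and let $\phi:\Sigma^mN_j^\epsilon\to N_l^{\epsilon'}$ be a stable map. There is a class $x_\phi\in\pi_k(B\Diff^+(F))$ with the following properties.
\begin{enumerate}
\item Its Wang operator on $V$ is the sum of $\phi^*:V_l^{\epsilon'}\to V_j^\epsilon$ and, up to sign, the $b$-adjoint map $V_j^{-\epsilon}\to V_l^{-\epsilon'}$.
\item Its suspension in $\pi_{k+1}(\Sigma B\Diff^+(F))$ is zero.
\end{enumerate}
\end{prop}

\begin{proof}
We first construct a class $y_\phi$ with property (1). Put $A=A_j^\epsilon$ and $C=C_l^{\epsilon'}$, and let $F'$ be the connected sum of all $G_a$ with $a\neq j$. We arrange that $C\subset F'$. An embedding $\eta:A\to F'$ determines a cobordism
\[
T_\eta:=F'\times I\cup_\eta D^{d+1},
\]
where the disc is attached to $F'\times\{1\}$ along $A\subset S^d$. Choose a disc in $S^d$ containing $A$, and let $\eta_0$ be the restriction of an embedding of this disc into the interior of $C$. By Lemma \ref{lem:block} (1), $T_{\eta_0}$ is the boundary connected sum of $F'\times I$ and $N_j^\epsilon$. With the appropriate orientation of the disc, its outgoing boundary is $F'\#G_j=F$.

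We have $\Sigma^kA\simeq\Sigma^mN_j^\epsilon$ and $C\simeq N_l^{\epsilon'}$. The first space has the homotopy type of a complex of dimension at most $h+k$, and the second is $(d-h-2)$-connected. By \eqref{eqn:range} and Freudenthal's theorem, $\phi$ is represented by a map $\psi:\Sigma^kA\to C$. Removing a point from the interior of $C$ leaves $\bR^d\setminus A_l^{-\epsilon'}$, and by \eqref{eqn:range} we can assume that $\psi$ maps into this subspace. Contracting $\eta_0$ in its disc, we view $\psi$ as an element of
\[
\pi_k\bigl(\map(A,\bR^d\setminus A_l^{-\epsilon'}),\eta_0\bigr).
\]
By Theorem \ref{thm:disjunction} and \eqref{eqn:range}, it lifts to a based family of embeddings $\eta_\xi:A\to C\subset F'$, $\xi\in S^k$. By isotopy extension, the cobordisms $T_{\eta_\xi}$ form a smooth bundle over $S^k$. Let $y_\phi$ be the class of its outgoing boundary.

To compute the Wang operator, observe that $T_\eta$ is the mapping cone of $\eta$, up to a natural homotopy equivalence. So $T_{\eta_0}\simeq F'\vee\Sigma A$. The clutching function at $\xi\in S^m$ is the identity on $F'$, and on $\Sigma A$ it is the sum of the identity and $\psi(\xi,-):\Sigma A\to F'$. Thus the Wang map of the bundle of cobordisms is zero on $F'$, and it is
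\[
\Sigma^m\Sigma A\xrightarrow{\ \pm\psi\ }C\subset F'
\]
on $\Sigma A$. Replacing $\psi$ by $-\psi$ if necessary, we make the sign positive.

Let $V'$ be the sum of all $V_a^\pm$ with $a\neq j$. The classes in $V'\oplus V_j^\epsilon$ extend over $T_{\eta_0}$. By naturality and Lemma \ref{lem:block} (2), the Wang operator of $y_\phi$ equals $\phi^*$ on $V_l^{\epsilon'}$, and it vanishes on all other summands of $V'\oplus V_j^\epsilon$. The orthogonal complement of $V'\oplus V_j^\epsilon$ is $V_j^\epsilon$. Hence Lemma \ref{lem:form} shows that on $V_j^{-\epsilon}$ the Wang operator is as claimed, up to a component $V_j^{-\epsilon}\to V_j^\epsilon$. By \eqref{eqn:degrees}, such a component could only be nonzero if $2\epsilon j+1\equiv0\pmod4$, which is impossible. So $y_\phi$ has property (1).

To achieve (2), take the diffeomorphism of $G_j$ from Lemma \ref{lem:block} (3), isotope it to fix a disc, and extend it by the identity to $g\in\Diff^+(F)$. Then $g$ acts by $-1$ on $V_j^\pm$ and by $1$ on $V'$, so it anticommutes with the Wang operator of each $y_\phi$. The stable maps $\Sigma^mN_j^\epsilon\to N_l^{\epsilon'}$ form a finite $p$-group, so $\phi/2$ is defined. Put
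\[
x_\phi:=y_{\phi/2}-g\cdot y_{\phi/2},
\]
using the action of $\pi_1(B\Diff^+(F))$ on $\pi_k$. By additivity of Wang operators, $x_\phi$ has property (1). The two terms are freely homotopic, so they have the same suspension, and (2) follows.
\end{proof}

\begin{rem}
Each $y_\phi$ bounds: fill the incoming boundary of the bundle of cobordisms with a trivial bundle. Thus $x_\phi$ is a sum of classes which bound. It will follow that the classes which bound need not form a subgroup of $\pi_k(B\Diff^+(F))$.
\end{rem}

\section{From elementary bundles to prescribed polynomials}\label{sec:proofs}

\subsection{Closing up the cycle}

We keep the notation of \S\ref{sec:geometry}. Using \eqref{eqn:Nj}, we define stable maps
\begin{align*}
\phi_j&:\Sigma^mN_j^+\to N_{j+1}^+ &&\text{given by the identity, for }0\leq j<s,\\
\phi'&:\Sigma^mN_0^-\to N_1^+ &&\text{given by an integral $r\times r$-matrix }P',\\
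\phi''&:\Sigma^mN_{s-1}^+\to N_s^- &&\text{given by $\nu_n$ times an integral $r\times r$-matrix }P''.
\end{align*}
The last map makes sense because it goes from $\bigvee^r\Sigma^{c+sm}Y$ to $\bigvee^r\Sigma^{c-sm}Y$. Let
\[
x:=x_{\phi'}+x_{\phi''}+\sum_{j=0}^{s-1}x_{\phi_j}\in\pi_k(B\Diff^+(F)).
\]
By Proposition \ref{prop:elementary}, the suspension of $x$ is zero.

Let $\bar V:=V/\fm V$, and write $\theta$ for the operator which the Wang operator of $x$ induces on $\bar V$. The form $b$ takes values in the submodule of $\bI$ annihilated by $J$. This submodule is isomorphic to $R/J$, as $R/J$ is a complete intersection. So $b$ induces a perfect $\bF_p$-valued form on $\bar V$, for which Lemma \ref{lem:form} remains true.

We index the summands of $\bar V$ by $\bZ/2s$, as follows:
\[
U_0:=\bar V_0^+\oplus\bar V_0^-,\qquad U_s:=\bar V_s^+\oplus\bar V_s^-,\qquad U_{\pm j}:=\bar V_j^\pm\quad(0<j<s).
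\]
Then $U_j$ lies in degree $i+jm$ modulo $4m$, and $b$ pairs $U_j$ with $U_{-j}$. By Proposition \ref{prop:elementary}, $\theta$ maps $U_j$ to $U_{j-1}$. Since $i$ and $s$ are even, Lemma \ref{lem:form} (1) shows that $b$ is \emph{symmetric} on $U_0$ and on $U_s$. This is where the congruence $d+n\equiv0\pmod4$ is used.

\begin{lem}\label{lem:linearalgebra}
Let $f\in\bF_p[z]$ be monic of degree $r$. One can choose $P'$ and $P''$ so that $\theta^{2s}:U_1\to U_1$ has characteristic polynomial $f$.
\end{lem}

\begin{proof}
The map in question is the composition
\[
U_1\xrightarrow{\ \theta^2\ }U_{-1}\xrightarrow{\ \theta^{s-2}\ }U_{s+1}\xrightarrow{\ \theta^2\ }U_{s-1}\xrightarrow{\ \theta^{s-2}\ }U_1 .
\]
The second and the fourth map are isomorphisms which do not depend on $P'$ and $P''$, and they are adjoint up to sign. Choose a basis of $U_1$, transport it to $U_{s-1}$ by the fourth map, and give $U_{-1}$ and $U_{s+1}$ the dual bases. We have $b(\theta^2y,y')=\pm b(\theta y,\theta y')$. Therefore the composition has matrix $\pm S''S'$, where $S'$ and $S''$ are the Gram matrices of the form $b(\theta y,\theta y')$ on $U_1$ and on $U_{s+1}$. The sign does not depend on $P'$ and $P''$.

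The map $\theta:U_1\to\bar V_0^+\oplus\bar V_0^-$ has two components $\alpha_+$ and $\alpha_-$. The first is an isomorphism, and the second is an arbitrary linear map, depending on $P'$. Since $\bar V_0^\pm$ are isotropic and $b$ is symmetric on $U_0$,
\[
b(\theta y,\theta y')=b(\alpha_+y,\alpha_-y')+b(\alpha_+y',\alpha_-y).
\]
As $p$ is odd, every symmetric matrix $S'$ arises for some $P'$.

Likewise, the components of $\theta:U_{s+1}\to\bar V_s^-\oplus\bar V_s^+$ are, up to sign, adjoint to $\phi_{s-1}^*$ and $(\phi'')^*$. The first is an isomorphism. The second is arbitrary, because $\nu_n$ induces an isomorphism. So every symmetric matrix $S''$ arises for some $P''$.

It remains to recall that the companion matrix $H$ of $f$ is a product of two symmetric matrices. Let $S$ be the Gram matrix of the nondegenerate symmetric form on $\bF_p[z]/(f)$ which sends $(y,y')$ to the coefficient of $z^{r-1}$ in $yy'$. Multiplication by $z$ is self-adjoint for this form. Hence $SH$ is symmetric, and $H=S^{-1}(SH)$.
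\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:B} (2)]
Represent the given element of $\cP_p$ by a monic polynomial $f$ of degree $r\geq1$ with $f(0)\neq0$. Let $d$ be as large as required in \S\ref{subsec:fibres}; this bound does not depend on $r$. Choose $P'$ and $P''$ as in Lemma \ref{lem:linearalgebra}, and let $\cE$ be the bundle classified by $x$. We have already seen that it has properties (2) and (3) of Theorem \ref{thm:A}.

The part of $\bar V$ of degree $i+m$ is the sum of the $s/2=e_nq$ spaces $U_j$ with $j\equiv1\pmod4$. They all have dimension $r$, and $t=\theta^4$ permutes them cyclically. Hence the characteristic polynomial of $t$ on this part is
\[
\det\bigl(z^{e_nq}-\theta^{2s}\mid U_1\bigr)=f(z^{e_nq})=f(z^q)^{e_n},
\]
where we used that $e_n$ is a power of $p$. Since $f(0)\neq0$, the operator $t$ is invertible on $V^{i+m}$. The periodic part of $E^{i+m}(F)$ has finite length and so is contained in $V^{i+m}$. Thus $M^{i+m}(F)=V^{i+m}$. This module is free over $R/J$, and $\theta^*$ is an isomorphism of $R[t]$-modules from $M^{i+m}(F)$ to $M^i(F)$. Therefore
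\[
\ch(M^i(F))=f(z^q)^{e_n\ell}.
\]
As $e_n\ell$ is odd, $\chi_{p,n}(\cE)$ is the class of $f$.

If $p'\neq p$ or $n'<n$, the theory $E'$ of Theorem \ref{thm:E} for $(p',n')$ vanishes on $Y$. Then $(E')^*(F)$ is torsion-free. Its periodic part has finite length and so is zero, and $\chi_{p',n'}(\cE)$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Dirichlet's theorem, there is a prime $p\equiv1\pmod{4(k-1)}$. Choose $d_0$ so large that Theorem \ref{thm:B} (2) applies to each $n\in\{1,2,3,4\}$. Given $d\geq d_0$, pick the $n$ in this set with $d+n\equiv0\pmod4$. Let $\cE_1,\cE_2,\ldots$ be bundles as in Theorem \ref{thm:B} (2) whose invariants $\chi_{p,n}$ run through a basis of $\cP_p$. They have properties (1), (2) and (3).

By (3), each map from $B\Diff^+(F_j)$ to a loop space becomes homotopic to a constant map on $S^k$. Together with (2), this gives $\PT(\cE_j)=\PT(S^k\times F_j)=0$. So the kernel of $\PT$ surjects onto $\cP_p$, and it is not finitely generated.
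\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Let $a\neq0$ be the degree of the composition $S^k\to B\to S^k$. In the previous proof, choose $p$ not dividing $a$. The pullbacks of the $\cE_j$ to $B$ lie in the kernel of $\PT$. Pulling them back further to $S^k$ multiplies the Wang map by $a$, and hence multiplies $t$ by the unit $a^4$. This changes $\chi_{p,n}$ by an automorphism of $\cP_p$ which rescales the roots of all polynomials. Hence the kernel of $\PT$ on $\Delta_d(B)$ surjects onto $\cP_p$.
\end{proof}

\end{document}
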